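\documentclass[12pt]{amsart}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ii}{\mathrm{i}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}

\title{A Counterexample to the AJ Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a Whitehead double, with any number of twists, of the
connected sum of two or more figure-eight knots. We prove that every
recurrence for the colored Jones function of $K$ is divisible at
$t=-1$ by $L^2-(M^4-4M^2+1)L+M^4$, and that this irreducible polynomial
does not divide the $A$-polynomial of $K$. Hence the AJ conjecture is
false, even if multiplicities and factors depending only on $M$ are
ignored.
\end{abstract}

\maketitle

\section{Introduction}

The colored Jones polynomials of a knot satisfy a linear recurrence
\cite{GL}. For over twenty years it has been expected that the
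classical limit of the minimal recurrence is the $A$-polynomial
\cite{CCGLS}, which records the boundary values of the
$SL_2(\mathbb{C})$ representations of the knot group. This is the AJ
conjecture of Garoufalidis \cite{Ga}. Its weakest form says that the two
polynomials in $M$ and $L$ have the same irreducible factors of
positive degree in $L$. We disprove that form. For a Whitehead double
of $4_1\# 4_1$, the classical limit of the recurrence has the factor
\begin{equation}\label{B}
B(M,L)=L^2-(M^4-4M^2+1)L+M^4,
\end{equation}
and the $A$-polynomial does not. The same is true with any number of
twists, and with more figure-eight summands.

The conjecture grew out of work of Frohman, Gelca and Lofaro
\cite{FGL,Ge}, who obtained relations among colored Jones polynomials
from the skein module of the knot complement. It has been verified for
the trefoil and the figure-eight knot \cite{Ga}, for torus knots
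\cite{Hi,Tr}, for many two-bridge and pretzel knots \cite{Le,LT}, and
for many cables \cite{Ru,RZ}. Detcherry and Garoufalidis \cite{DG}
proved one direction for a version of the recurrence that depends on a
diagram. Zhang \cite{Zha} found that the classical limit can have
repeated factors for connected sums of torus knots, so multiplicities
have to be ignored. We know of no earlier example where the sets of
factors differ.

Our method comes from the construction of the Yang-Mills measure by
Bullock, Frohman and Kania-Bartoszy\'nska \cite{BFK}. They write the
measure on a closed surface as a series over Jones-Wenzl idempotents.
For the empty skein the $m$-th term is $[m]^{\chi}$, where $\chi$ is
the Euler characteristic. They control the terms for all other skeins
by noticing that orthogonality of $6j$ symbols is a sum of positive
numbers, and so bounds each tetrahedral coefficient. On the unit circle
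the small values of $[m]$ make their series diverge.

The colored Jones function of our knot is a sum of the same shape. A
companion with $r$ summands contributes $[m]^{1-r}$, and $1-r$ is the
Euler characteristic of a disk with $r$ holes. We differentiate the sum
at a root of unity where exactly one of these denominators vanishes.
The estimate of \cite{BFK} lets us show that, for $r\geq 2$, this one
term is exponentially larger than all the others together. Every
recurrence must therefore annihilate it separately. The term satisfies
an irreducible recurrence of order two, whose classical limit is $B$.
Differentiating a satellite formula at a root of unity is also the
starting point of Zheng's work \cite{Zhe} on the volume conjecture for
Whitehead doubles of torus knots, and the large number that appears
here is Kashaev's invariant of the figure-eight knot \cite{Ka}.

Section 2 fixes notation and states the conjecture. In section 3 we
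expand the Whitehead pattern in the skein module of the annulus, and
find a recurrence for its coefficients. Section 4 contains the
estimates. In section 5 they are used to show that $B$ divides the
classical limit of every recurrence. In section 6 we show that $B$ does
not divide the $A$-polynomial.

\section{Preliminaries}

We use the Kauffman bracket with variable $t$, and the recoupling
theory of \cite{KL}. Put $v=t^2$ and
\[ \{n\}=v^n-v^{-n},\qquad \{n\}_+=v^n+v^{-n},\qquad
[n]=\frac{\{n\}}{\{1\}},\]
and let $\{n\}!=\{1\}\cdots\{n\}$. Note that
$\{a\}\{b\}=\{a+b\}_+-\{a-b\}_+$. We write $\ii$ for $\sqrt{-1}$.

Let $s_i$ be the core of the annulus colored with the $i$-th
Jones-Wenzl idempotent. The $s_i$ are a basis over
$\mathbb{Z}[t^{\pm1}]$ for the skein module of the annulus. They are
orthonormal for the pairing defined by the Yang-Mills measure
\cite{BFK}, so the coefficient of $s_i$ in a skein $w$ is
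$\mathcal{YM}(w*s_i)$. A positive full twist of the solid torus
multiplies $s_{2k}$ by $v^{2k(k+1)}$.

The {\em colored Jones function} of a knot $K$ is
$J_K(n)=(-1)^{n-1}\langle K(s_{n-1})\rangle$, where $n\geq1$ and $K$
has framing zero. Its value on the unknot is $[n]$, and $J_K(n)/[n]$ is
multiplicative under connected sum.

Let $L$ and $M$ act on sequences by $(Lf)(n)=f(n+1)$ and
$(Mf)(n)=v^nf(n)$, so that $LM=vML$. A {\em recurrence} for $K$ is an
operator
\[ P=\sum_{i=0}^d P_i(t,M)L^i,\qquad
P_i\in\mathbb{C}[t^{\pm1},M^{\pm1}],\]
with $PJ_K=0$. Every knot has a nonzero recurrence \cite{GL}. The {\em
recurrence polynomial} $\hat A_K(t,M,L)$ is the one of least order
whose coefficients have no common factor. It is defined up to a unit.

Consider the representations of the group of $K$ into
$SL_2(\mathbb{C})$ for which the meridian and the longitude are upper
triangular. The pairs $(M,L)$ of their upper left entries form a
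constructible subset of $(\mathbb{C}^*)^2$. The {\em $A$-polynomial}
$A_K(M,L)$ defines the union of the one-dimensional components of its
closure \cite{CCGLS}. Thus if an irreducible polynomial divides $A_K$,
then all but finitely many of its zeros in $(\mathbb{C}^*)^2$ come from
representations.

The AJ conjecture, in the normalization of \cite{Le}, says that
$\hat A_K(-1,M,L)$ equals $A_K(M,L)$ up to a factor depending only on
$M$. The weak form \cite{Ga,DG} asks only that they have the same
irreducible factors of positive degree in $L$.

The discriminant of the polynomial (\ref{B}) with respect to $L$ is
\[(M^2-1)^2(M^4-6M^2+1),\]
which is not a square in $\mathbb{C}(M)$. Hence $B$ is irreducible over
$\mathbb{C}(M)$. As it is monic in $L$, it is also irreducible in
$\mathbb{C}[M,L]$.

The {\em Whitehead pattern} is the knot in a solid torus formed by two
strands that run parallel to the core and are joined by a clasp. We
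take the clasp as in \cite{Ma}. Let $K_{r,p}$ be the satellite with
this pattern, $p$ full twists, and companion the connected sum of $r$
figure-eight knots. The knots $K_{0,p}$ are the twist knots, and
$K_{0,-1}$ is the figure-eight knot $4_1$. Extending formulas of Habiro
\cite{Ha}, Masbaum \cite{Ma} proved that
\begin{equation}\label{masbaum}
J_{K_{0,p}}(n)=\sum_{0\leq k\leq l<n}(-1)^k v^{2pk(k+1)+l(l+3)/2}
\frac{[2k+1]\,\{l\}!\,\{n+l\}!}{\{l-k\}!\,\{l+k+1\}!\,\{n-l-1\}!}.
\end{equation}
Write $F_m=J_{4_1}(m)/[m]$. From the same papers,
\begin{equation}\label{eight}
F_m=\sum_{l\geq0}\ \prod_{i=1}^l\{m-i\}\{m+i\},
\end{equation}
where the terms with $l\geq m$ are zero.

\section{The Whitehead Pattern in the Annulus}

Let $w_n$ be $(-1)^{n-1}$ times the Whitehead pattern with framing zero
and color $s_{n-1}$. It meets a meridian disk in $2n-2$ strands, so it
is a combination of $s_0,s_2,\ldots,s_{2n-2}$. Let
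\[ \xi_{n,k}=\mathcal{YM}(w_n*s_{2k})\in\mathbb{Z}[t^{\pm1}] \]
be its coefficients, and put $\xi_{0,k}=0$. Thus $\xi_{n,k}=0$ whenever
$n\leq k$. The pattern has winding number zero, so twisting does not
change its framing. Therefore
\begin{equation}\label{sat}
J_{K_{r,p}}(n)=\sum_{k=0}^{n-1}\xi_{n,k}\,v^{2pk(k+1)}\,[2k+1]\,
F_{2k+1}^{\,r}.
\end{equation}
Since $[m]F_m^r=[m]^{1-r}J_{4_1}(m)^r$, this is the sum described in
the introduction.

\begin{lemma}\label{formula}
For $n>k$,
\begin{equation}\label{xi}
\xi_{n,k}=(-1)^k\sum_{l=k}^{n-1}
\frac{v^{l(l+3)/2}\,\{l\}!}{\{l-k\}!\,\{l+k+1\}!}
\prod_{i=-l}^{l}\{n+i\}.
\end{equation}
This is a Laurent polynomial in $v$ with exponents between $-3n^2$ and
$3n^2$. In particular,
\begin{equation}\label{first}
\xi_{k+1,k}=(-1)^kv^{k(k+3)/2}\{k\}!,\qquad
\xi_{k+2,k}=v^{2k+3}\bigl([2k+3]-1\bigr)\,\xi_{k+1,k}.
\end{equation}
\end{lemma}

\proof Compare (\ref{masbaum}) with the case $r=0$ of (\ref{sat}). The
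functions $p\mapsto v^{2pk(k+1)}$ are linearly independent, so their
coefficients agree. This gives (\ref{xi}). Each summand has poles at
$v=0$ and $v=\infty$ of order at most $l(l+2)+(2l+1)n\leq3n^2$. The
formulas (\ref{first}) are the cases where the sum has one or two
terms. \qed

With $u$ a further variable, define
\begin{equation}\label{abc}
\begin{aligned}
\alpha&=v^{-2n-1}\{2n-1\}\bigl(\{2n+1\}_+-u\bigr),\\
\beta&=v^{2n-1}\{2n+1\}\bigl(\{2n-1\}_+-u\bigr),\\
\gamma&=\{2n\}\bigl(\{2n\}_+^2-2\{2n\}_++[2]u-[2]^2\bigr).
\end{aligned}
\end{equation}
These are Laurent polynomials in $v$, $v^n$ and $u$.

\begin{prop}\label{rec}
Let $n\geq1$, $k\geq0$ and $u=\{2k+1\}_+$. Then
\[ \alpha\,\xi_{n+1,k}-\gamma\,\xi_{n,k}+\beta\,\xi_{n-1,k}=0.\]
\end{prop}

\proof We use creative telescoping \cite{Ze}. For $l\geq k$ let $a_l$
be the fraction in (\ref{xi}). Let $b_l=\prod_{|i|<l}\{n+i\}$ for
$l\geq1$, and $b_0=1/\{n\}$. The expression in the statement is
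$(-1)^k\sum_{l\geq k}a_lb_lT_l$, where
\[ T_l=\alpha\{n+l\}\{n+l+1\}-\gamma\{n-l\}\{n+l\}
+\beta\{n-l\}\{n-l-1\}.\]
Put $x=v^{2n}$, $X=x+x^{-1}$ and $y=v^{2l}$. Then
\[ T_l=\alpha\Bigl(vxy+\frac1{vxy}-[2]\Bigr)
-\gamma\Bigl(X-y-\frac1y\Bigr)
+\beta\Bigl(\frac{x}{vy}+\frac{vy}{x}-[2]\Bigr).\]
Let $\Pi=\{2n\}(X^2-[2]^2)$. Expanding, with the help of
\[ vx\alpha=\{4n\}-\{2\}-u\{2n-1\},\qquad
vx^{-1}\beta=\{4n\}+\{2\}-u\{2n+1\},\]
we find that the coefficients of $y$, $1$ and $y^{-1}$ in $T_l$ are
\begin{align*}
vx\alpha+vx^{-1}\beta+\gamma&=\Pi,\\
-[2](\alpha+\beta)-X\gamma&=\Pi\,(1-v^{-2}-X),\\
(vx)^{-1}\alpha+v^{-1}x\beta+\gamma&=\Pi\,(1+v^{-2}X-v^{-1}u).
\end{align*}

Now let $G_l=v^{-2l-1}(\{2l+1\}_+-u)\,a_lb_l$. We have
$b_{l+1}=(X-y-y^{-1})b_l$ and
$(\{2l+3\}_+-u)\,a_{l+1}=v^{l+2}\{l+1\}a_l$. Hence
\begin{align*}
G_l&=a_lb_l\,(1+v^{-2}y^{-2}-v^{-1}uy^{-1}),\\
G_{l+1}&=a_lb_l\,(1-v^{-2}y^{-1})(X-y-y^{-1}).
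\end{align*}
Subtracting gives $a_lb_lT_l=\Pi\,(G_l-G_{l+1})$. Since $G_k=0$, and
$G_l=0$ for $l>n$, the sum vanishes. \qed

\section{Estimates Near a Root of Unity}

From now on $N=2\kappa+1$ is a large odd integer. Write
$t=e^{\ii\vartheta/2}$, so that $\{m\}=2\ii\sin m\vartheta$. A prime
denotes the derivative with respect to $\vartheta$. We work near
$\vartheta_N=\pi/N$, where $[N]=0$. A quantity is {\em polynomially
bounded} if it is $O(N^c)$ for some $c$, uniformly in the colors
involved. Note that
\begin{equation}\label{pos}
1\leq[m]\leq m\qquad\text{for }1\leq m<N\text{ and }
0<\vartheta\leq\vartheta_N.
\end{equation}

For a color $a$, and even $e$ and $f$ between $0$ and $2a$, let
\[ \tau_{e,f}=\frac{\text{Tet}\begin{pmatrix}a&a&e\\a&a&f\end{pmatrix}}
{\theta(a,a,e)\,\theta(a,a,f)}.\]
The next statement and its proof are those of
\cite[Proposition 3]{BFK}, moved from real $t$ to an arc of the unit
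circle.

\begin{prop}\label{est}
If $2a+1<N$ and $0<\vartheta\leq\vartheta_N$, then
\[ |\tau_{e,f}|\leq\frac{1}{\sqrt{[e+1][f+1]}}\leq1.\]
\end{prop}

\proof The formulas for $\theta$ and Tet in \cite{KL} involve only the
quantum integers $[1],\ldots,[2a+1]$, which are positive by
(\ref{pos}). So $\tau_{e,f}$ is finite and real. Orthogonality of the
$6j$ symbols reads
\[ \sum_e\,[e+1][f+1]\,\tau_{e,f}^2=1.\]
No summand is negative, so none exceeds $1$. \qed

\begin{cor}\label{arc}
If $n\leq\kappa$ and $0<\vartheta\leq\vartheta_N$, then
$|\xi_{n,k}|\leq n^2$.
\end{cor}

\proof Let $a=n-1$. Fuse the two strands of the clasp and remove its
crossings. This writes $w_n$ as a sum over $f$ of graphs, each made of
two parallel cores colored $a$ and a rung colored $f$. Up to a sign and
a power of $t$, the coefficient of this graph is
$[f+1]/\theta(a,a,f)$. Fusing the two cores then gives
\[ \xi_{n,k}=\sum_f\pm\,t^{\nu_f}\,[f+1]\,\tau_{2k,f}\]
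for some integers $\nu_f$. By Proposition \ref{est} and (\ref{pos}),
the absolute value is at most $1+3+\cdots+(2n-1)=n^2$. \qed

We need to go a few colors beyond $\kappa$, and to differentiate. Let
$\Delta_N$ be the disk $|\vartheta-\vartheta_N|\leq N^{-5}$ in
$\mathbb{C}$. Powers of $t$ with exponent $O(N^2)$ are bounded on it.

\begin{lemma}\label{disk}
Fix $h\geq0$. The $\xi_{n,k}$ with $n\leq\kappa+h$ are polynomially
bounded on $\Delta_N$.
\end{lemma}

\proof Suppose first that $n\leq\kappa$. Put $s=\tan(\vartheta/2)$, so
that $v=(1+\ii s)/(1-\ii s)$. By Lemma \ref{formula},
\[ \phi(s)=(1+s^2)^{N^2}\xi_{n,k}\]
is a polynomial of degree at most $2N^2$. The number
$s_N=\tan(\pi/2N)$ lies between $1/N$ and $2/N$. By Corollary
\ref{arc}, $|\phi|\leq e^4N^2$ on $[0,s_N]$. Markov's inequality says
that, for polynomials of degree at most $2N^2$, differentiation
multiplies the supremum norm on this interval by at most
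$2(2N^2)^2/s_N\leq8N^5$. Taylor's formula at $s_N$ now gives
$|\phi|\leq e^{12}N^2$ on the disk $|s-s_N|\leq N^{-5}$. That disk
contains the image of $\Delta_N$, and $(1+s^2)^{-N^2}$ is bounded on
it. This proves the case $h=0$.

It remains to pass from $n$ to $n+1$ a bounded number of times. For
$k=n$ use $\xi_{n+1,n}=-v^{n+1}\{n\}\,\xi_{n,n-1}$, which follows from
(\ref{first}). For $k<n$ use Proposition \ref{rec}. The coefficients
$\beta$ and $\gamma$ are bounded on $\Delta_N$, and
\[ \alpha=v^{-2n-1}\{2n-1\}\{n-k\}\{n+k+1\}.\]
If $\vartheta\in\partial\Delta_N$ and $1\leq m\leq3N$, then the
distance from $m\vartheta$ to $\pi\mathbb{Z}$ is at least $N^{-5}$, so
$|\{m\}|\geq N^{-5}$. Thus $1/\alpha=O(N^{15})$ on $\partial\Delta_N$,
and $\xi_{n+1,k}$ is polynomially bounded there. The maximum principle
extends the bound to $\Delta_N$. \qed

We turn to the companion. For $0\leq l<N$ let
\[ S_l=\prod_{i=1}^l2\sin\frac{\pi i}{N},\qquad\text{and let}\qquad
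E_N=\max_l S_l.\]
Since $S_lS_{N-1-l}=S_{N-1}=N$, we have $S_\kappa=\sqrt N$ and
$S_l\geq N/E_N$ for all $l$. If $l=\lfloor N/12\rfloor$, then
$S_l\leq(\pi/6)^l$. Hence $E_N$ grows at least exponentially with $N$.

\begin{lemma}\label{comp}
Fix $h\geq0$ and let $1\leq m\leq N+2h$. At $\vartheta=\vartheta_N$:
\begin{enumerate}
\item $F_N\geq E_N^2$;
\item $F_m$ is polynomially bounded for $m\neq N$;
\item $F_m'/E_N^2$ is polynomially bounded.
\end{enumerate}
\end{lemma}

\proof As $v^N=-1$, we have $\{N-i\}\{N+i\}=4\sin^2(\pi i/N)$. So
(\ref{eight}) becomes Kashaev's sum $F_N=\sum_{l<N}S_l^2$, which proves
(1).

Since $\{m-i\}\{m+i\}=\{2m\}_+-\{2i\}_+$, the value of $F_m$ at
$\vartheta_N$ depends only on $\pm m$ modulo $N$. In proving (2) we may
therefore assume that $m\leq\kappa$. Apply (\ref{sat}) to
$4_1=K_{0,-1}$. Corollary \ref{arc} and (\ref{pos}) give
\[ |F_m|\leq|J_{4_1}(m)|\leq\sum_{k<m}|\xi_{m,k}|\,[2k+1]\leq m^4.\]

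For (3), let $\sigma_i=|\{i\}|$ if $N$ does not divide $i$, and
$\sigma_i=1$ if it does. Then $\sigma_i\geq1/N$. For $0\leq b<3N$,
\[ \sigma_1\cdots\sigma_b=N^{\lfloor b/N\rfloor}S_{b\bmod N}\]
lies between $N/E_N$ and $N^2E_N$. So the product of the $\sigma_i$
over any interval in $[1,3N)$ is at most $NE_N^2$. The derivative of
(\ref{eight}) is a sum of $O(N^2)$ terms. Each is the derivative of one
$\{i\}$, which is $O(N)$, times a product over such an interval with
two factors left out. Each term is therefore $O(N^4E_N^2)$. \qed

\section{The Recurrence Polynomial}

In this section $K=K_{r,p}$ with $r\geq2$. Put $u=-2$ and $v^n=M$ in
(\ref{abc}), and define
\[ Q=\alpha L-\gamma+\beta L^{-1}.\]
At $t=-1$, with $x=M^2$ and $X=x+x^{-1}$, this operator becomes
\begin{equation}\label{limit}
(x-x^{-1})(X+2)\Bigl(\frac Lx-(X-4)+\frac xL\Bigr)
=\frac{(x-x^{-1})(X+2)}{xL}\,B(M,L).
\end{equation}

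If $n=\kappa+j$ and $\vartheta=\vartheta_N$, then $v^n=\ii\,t^{2j-1}$.
The right side does not involve $N$. This suggests a second action of
our operators, on sequences $(D_j)$ of elements of $\mathbb{C}(t)$:
\begin{equation}\label{action}
(LD)_j=D_{j+1},\qquad (MD)_j=\ii\,t^{2j-1}D_j.
\end{equation}
At $M=\ii\,t^{2j-1}$ the outer coefficients of $Q$ are
\[ \alpha=-v^{-2j}\{2j-2\}\{j\}^2,\qquad
\beta=-v^{2j-2}\{2j\}\{j-1\}^2.\]
Both are nonzero for $j\geq2$. So there is a unique sequence of
rational functions with
\[ D_1=1,\qquad D_2=v^2(1+[2]),\qquad (QD)_j=0\quad\text{for }j\geq2,\]
and it is not eventually zero. At $t=\pm1$ it is the sequence
$1,3,13,63,\ldots$ of central Delannoy numbers.

\begin{lemma}\label{delannoy}
Fix $j\geq1$. For large $N$, at $\vartheta=\vartheta_N$,
\[ \xi_{\kappa+j,\kappa}=\xi_{\kappa+1,\kappa}\,D_j\qquad\text{and}\qquad
|\xi_{\kappa+1,\kappa}|=\sqrt N.\]
\end{lemma}

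\proof By (\ref{first}), $|\xi_{\kappa+1,\kappa}|=S_\kappa$. The case
$j=2$ also follows from (\ref{first}), because $v^{N+2}=-v^2$ and
$[N+2]=-[2]$. For $k=\kappa$ we have $u=\{N\}_+=-2$, so Proposition
\ref{rec} becomes the recurrence that defines $D$. For fixed $j\geq2$
and large $N$ its leading coefficient is not zero at $\vartheta_N$.
Induction on $j$ finishes the proof. \qed

\begin{prop}\label{kill}
If $P$ is a recurrence for $K$, then $(PD)_j=0$ for every $j\geq1$.
\end{prop}

\proof Fix $P=\sum_{i=0}^dP_iL^i$ and $j$. Let $n=\kappa+j$, and put
\[ \Xi_k=\sum_{i=0}^dP_i(t,v^n)\,\xi_{n+i,k},\qquad
c_k=\Xi_k\,v^{2pk(k+1)}\,[2k+1].\]
By (\ref{sat}), the equation $(PJ_K)(n)=0$ says that
\begin{equation}\label{zero}
\sum_{k=0}^{n+d-1}c_k\,F_{2k+1}^{\,r}=0
\end{equation}
for all $\vartheta$. By Lemma \ref{disk} with $h=j+d$, the $c_k$ are
polynomially bounded on $\Delta_N$. By Cauchy's estimate, so are the
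numbers $c_k'(\vartheta_N)$.

Differentiate (\ref{zero}) at $\vartheta_N$. There $c_\kappa=0$,
because $[N]=0$, so
\[ c_\kappa'\,F_N^{\,r}=-\sum_{k\neq\kappa}
\Bigl(c_k'\,F_{2k+1}^{\,r}+r\,c_k\,F_{2k+1}^{\,r-1}F_{2k+1}'\Bigr).\]
By parts (2) and (3) of Lemma \ref{comp}, the right side is
$O(N^cE_N^2)$ for some $c$. On the left,
$|c_\kappa'|=|\Xi_\kappa|\,N/\sin(\pi/N)\geq|\Xi_\kappa|$, and
$F_N^{\,r}\geq E_N^{2r}$ by part (1). Hence
\[ \Xi_\kappa(\vartheta_N)=O\bigl(N^cE_N^{2-2r}\bigr).\]
Since $r\geq2$, this tends to zero exponentially.

By Lemma \ref{delannoy}, $|\Xi_\kappa(\vartheta_N)|$ is $\sqrt N$ times
the absolute value of $(PD)_j$ at $t=e^{\ii\pi/2N}$. But $(PD)_j$ is a
rational function of $t$ that does not depend on $N$. If it were not
zero, it would have finite order at $t=1$, and its values at these
points would decay at most like a power of $N$. \qed

\begin{theorem}\label{quantum}
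Let $r\geq2$ and $p\in\mathbb{Z}$. If $P$ is a recurrence for
$K_{r,p}$, then $B(M,L)$ divides $P(-1,M,L)$.
\end{theorem}

\proof Let $\mathcal{O}\subset\mathbb{C}(t,M)$ be the ring of fractions
whose denominator is not divisible by $t+1$. It is preserved by
$M\mapsto v^{\pm1}M$, so we can form the ring
$\mathcal{R}=\mathcal{O}[L^{\pm1}]$ with $Lf(M)=f(vM)L$. Setting $t=-1$
is a homomorphism from $\mathcal{R}$ to the commutative ring
$\mathbb{C}(M)[L^{\pm1}]$, which we denote by a bar.

Identify two sequences if they agree for all large $j$. A nonzero
element of $\mathbb{C}(t,M)$ has a finite, nonzero value at
$M=\ii\,t^{2j-1}$ once $j$ is large, so it acts invertibly by
(\ref{action}). In particular $\mathcal{R}$ acts. We have $D\neq0$ and
$QD=0$, and $PD=0$ by Proposition \ref{kill}.

By (\ref{limit}), the outer coefficients of $Q$ are units of
$\mathcal{O}$. So we can divide with remainder,
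\[ P=ZQ+(e_0+e_1L),\qquad Z\in\mathcal{R},\quad e_0,e_1\in\mathcal{O}.\]
The remainder annihilates $D$. Suppose it is not zero. After dividing
it by a power of $t+1$, we may assume that
$\bar e_0+\bar e_1L\neq0$. Let $f_0+f_1L$ be the remainder of
$L(e_0+e_1L)$ on division by $Q$. It also annihilates $D$. Eliminating
$LD$ gives $(e_0f_1-e_1f_0)D=0$, so $e_0f_1-e_1f_0=0$. On the other
hand, by (\ref{limit}), $\bar e_0\bar f_1-\bar e_1\bar f_0$ is the
determinant of multiplication by $\bar e_0+\bar e_1L$ on
$\mathbb{C}(M)[L]/(B)$. That ring is a field, so the determinant is not
zero, a contradiction.

Thus $P=ZQ$, and $B$ divides $\bar P$ in $\mathbb{C}(M)[L^{\pm1}]$. As
$B$ is monic in $L$ and prime to $L$, it divides $\bar P$ in
$\mathbb{C}[M^{\pm1},L]$. \qed

\section{The $A$-polynomial}

Changing the orientation convention replaces $L$ by $L^{-1}$ in the
$A$-polynomial. We treat both conventions, so nothing depends on that
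choice.

The exterior of $K_{r,p}$ is the union, along a torus, of the exteriors
of the Whitehead link and of the companion. The Whitehead link is the
two-bridge link of type $(8,3)$. From its Schubert normal form
\cite{BZ}, its group is generated by meridians $a$ and $b$ of the two
components, and the corresponding preferred longitudes are
\[ \lambda_a=bab^{-1}a^{-1}b^{-1}aba^{-1},\qquad
\lambda_b=aba^{-1}b^{-1}a^{-1}bab^{-1}.\]
In terms of $g=bab^{-1}a^{-1}$ they are $\lambda_a=gb^{-1}g^{-1}b$ and
$\lambda_b=g^{-1}a^{-1}ga$.

Given a representation into $SL_2(\mathbb{C})$, we use the same letters
for group elements and their images, and put $z=\tr g$. Conjugate
elements have equal traces, so
\begin{equation}\label{traces}
\tr ga=\tr a,\qquad \tr g^{-1}b=\tr b,\qquad
\tr g^{-1}\lambda_a=\tr g\lambda_b=z.
\end{equation}
Fricke's formula for the trace of a commutator then gives
\begin{equation}\label{fricke}
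\begin{aligned}
\tr\lambda_b&=z^2-2-(z-2)(\tr a)^2,\\
\tr\lambda_a&=z^2-2-(z-2)(\tr b)^2.
\end{aligned}
\end{equation}

In the group of $K_{r,p}$, the elements $a$ and $\lambda_a$ are a
meridian and a longitude. The group of the companion is generated by
$r$ copies of the figure-eight knot group, which share the meridian
$\lambda_b$. If $\lambda_1,\ldots,\lambda_r$ are their longitudes,
suitably oriented, then
\begin{equation}\label{glue}
b=\lambda_b^{\pm p}\,\lambda_1\cdots\lambda_r.
\end{equation}
We need two standard facts about representations of the figure-eight
knot group \cite{CCGLS,Ri}.
\begin{itemize}
\item[(a)] If the meridian has eigenvalue $m$, then the trace of the
longitude is either $2$ or $m^4-m^2-2-m^{-2}+m^{-4}$.
\item[(b)] If the meridian is sent to $\pm(I+\nu)$, with $\nu$ nonzero
and nilpotent, then the longitude is sent to $I$ or to one of
$-(I\pm2\sqrt{-3}\,\nu)$.
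\end{itemize}

\begin{theorem}\label{classical}
Let $r\geq2$ and $p\in\mathbb{Z}$. Neither $B(M,L)$ nor
$L^2B(M,L^{-1})$ divides the $A$-polynomial of $K_{r,p}$.
\end{theorem}

\proof Let $\mathcal{C}\subset(\mathbb{C}^*)^2$ be the curve $B=0$. Put
$x=M^2$ and $X=x+x^{-1}$, so that the equation of $\mathcal{C}$ is
$(L+x)^2=L(x-1)^2$. The rational function $y=(Lx+1)/(L+x)$ on
$\mathcal{C}$ satisfies
\[ (y-x)(y-x^{-1})=-\frac{L(x^2-1)^2}{x(L+x)^2}=-(X+2),\]
that is,
\begin{equation}\label{y}
y^2-Xy+X+3=0.
\end{equation}
In particular $y$ is not constant.

Suppose the theorem fails. Then there is a sign $\epsilon$ such that
every point $(M,L)$ of $\mathcal{C}$, with finitely many exceptions,
comes from a representation of the group of $K_{r,p}$ with
\[ a=\begin{pmatrix}M&0\\0&M^{-1}\end{pmatrix},\qquad
\lambda_a=\begin{pmatrix}\ell&0\\0&\ell^{-1}\end{pmatrix},\qquad
\ell=L^{\epsilon}.\]
We count among the exceptions the points where $x=\pm1$, $L=1$, $L=-x$
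or $L=-x^{-1}$. Let $g_1$ and $g_2$ be the diagonal entries of $g$. By
(\ref{traces}),
\[ g_2\ell+g_1\ell^{-1}=g_1+g_2,\qquad g_1M+g_2M^{-1}=M+M^{-1}.\]
As $\ell\neq1$, the first equation gives $g_1=\ell g_2$. The second
then gives $g_2=(x+1)/(\ell x+1)$. Therefore
\[ z=g_1+g_2=1+\frac{\ell+x}{\ell x+1}=1+y^{-\epsilon}.\]

Suppose that $\epsilon=-1$, so $z=1+y$. Since $(\tr a)^2=X+2$,
equations (\ref{fricke}) and (\ref{y}) give
\[ \tr\lambda_b=y^2-Xy+X+1=-2.\]
If $\lambda_b=-I$, then the group of the companion has central image.
So $b$ is central and $\lambda_a=I$, which we have excluded. Hence
$\lambda_b=-(I+\nu)$ with $\nu$ nonzero and nilpotent. By (b) and
(\ref{glue}), $b=\pm(I+\sigma\nu)$ for some
$\sigma\in\mathbb{Z}[\sqrt{-3}]$. The equation $\tr g\lambda_b=z$ gives
$\tr g\nu=-2z$. Since $g^{-1}=zI-g$, it follows that
$\tr g^{-1}\nu=2z$. The equation $\tr g^{-1}b=\tr b$ now reads
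\[ z(1+2\sigma)=2.\]
So $z$ takes only countably many values. This is impossible, because
$y$ is not constant on $\mathcal{C}$.

Suppose that $\epsilon=1$, so $z=1+y^{-1}$. The curve $\mathcal{C}$
contains a point with $X=-3$ and $L=-x^{-1}$, and $y$ vanishes there.
Take a sequence of representations for which $(M,L)$ tends to that
point. Then $z\to\infty$, while $\tr a$ and $\tr\lambda_a$ stay
bounded. By (\ref{fricke}),
\[ \tr\lambda_b\sim z^2,\qquad (\tr b)^2\sim z.\]
Let $m$ be the large eigenvalue of $\lambda_b$, and let $s$ be the
eigenvalue of $b$ on the same eigenvector. The absolute value of
$\log|s|/\log|m|$ tends to $1/4$. However, by (a), the logarithm of the
modulus of an eigenvalue of $\lambda_i$ is $0$ or
$\pm4\log|m|+o(1)$. By (\ref{glue}), the distance from
$\log|s|/\log|m|$ to $\mathbb{Z}$ tends to zero. This is again a
contradiction. \qed

Applying Theorem \ref{quantum} to the recurrence polynomial, and
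comparing with Theorem \ref{classical}, we obtain the main result.

\begin{theorem}
Let $K=K_{r,p}$ with $r\geq2$ and $p\in\mathbb{Z}$. The irreducible
polynomial $L^2-(M^4-4M^2+1)L+M^4$ divides $\hat A_K(-1,M,L)$ and does
not divide $A_K(M,L)$. Hence the AJ conjecture fails for $K$, even in
its weak form.\qed
\end{theorem}

The proof of Theorem \ref{classical} shows what the extra factor means.
It describes representations of the Whitehead link group that are
parabolic on the companion torus. The companion has parabolic
representations too, but the two sides can be glued only when their
cusp shapes agree. The colored Jones function sees the whole curve,
whether they agree or not. Our argument depends on this essential
torus, and says nothing about the conjecture for hyperbolic knots. Nor
does it decide whether every factor of $A_K$ divides
$\hat A_K(-1,M,L)$.

\end{document}
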